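\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\numberwithin{equation}{section}

\title[Algebraic approximation of CM periods]{Algebraic Approximation of CM Elliptic Periods:\\ A Product Inequality Uniform in the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
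We prove an inequality that limits the joint quality of several
approximations to a nonzero period $\omega$ of a CM elliptic curve by
elements of an arbitrary number field. With one approximant it gives a
transcendence measure showing that Mahler's exponent of $\omega$ in degree
$n$ is $O(n\log 2n)$, which is optimal up to the logarithm. This extends
the Chudnovskys' bound for powers of the lemniscate period to all CM
periods and all polynomials. With many approximants it makes their
exponent-two theorem quantitative: for a real period over $\Q$, only
$O(\eps^{-3}\log^2(2/\eps))$ reduced fractions satisfy
$|\omega-p/q|<q^{-2-\eps}$. The geometric ingredient is an interpolation
theorem whose weights need only be separated by a factor linear in the
number of variables.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
G.~V. and D.~V. Chudnovsky \cite{CC} recently proved two theorems on
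elliptic periods. A nonzero real period of a CM elliptic curve over $\Q$
has irrationality exponent $\mu=2$, and the $n$th power of the lemniscate
period has exponent $O(n\log 2n)$. The first theorem gives no bound for
the number of exceptional fractions, and the extension of the second to
other CM lattices is left open there. We derive stronger forms of both
from one inequality.

Write $h(\beta)$ for the absolute logarithmic Weil height, and $H(P)$ for
the largest absolute value of a coefficient of $P\in\Z[X]$. Mahler's
exponent $\mathsf w_n(\xi)$ is the supremum of the $w$ such that
$0<|P(\xi)|\le H(P)^{-w}$ for infinitely many $P$ of degree at most $n$.
For real transcendental $\xi$ one has $\mu(\xi^n)\le1+\mathsf w_n(\xi)$,
and the box principle gives $\mathsf w_n(\xi)\ge n$. For nonreal
transcendental $\xi$ it gives $\mathsf w_n(\xi)\ge(n-1)/2$.

Throughout, $E$ is an elliptic curve and $\eta$ a nonzero invariant
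differential, both defined over a nonreal number field $k_0\subset\C$.
The period lattice is $\Lambda$, and $\omega$ is any nonzero element of
$\Lambda$. If $E$ has complex multiplication, we fix a nonreal $\tau$
with $\tau\Lambda\subset\Lambda$ and require $\tau\in k_0$. The letters
$C$ and $c$ denote effectively computable positive constants depending
only on these data. Their values may change from one occurrence to the
next.

\begin{mainresult}[Approximation in every degree]\label{main:degree}
Put $\Psi(n)=n\log2n$ if $E$ has complex multiplication, and
$\Psi(n)=(n\log 2n)^2$ otherwise. For every algebraic number $\beta$ and
every nonzero $P\in\Z[X]$, each of degree at most $n$, where $n\ge1$,
\begin{align}
 \log|\omega-\beta|&\ge-C\Psi(n)\,\bigl(n\,h(\beta)+n\log2n\bigr),
 \label{eq:approx}\\
 \log|P(\omega)|&\ge-C\Psi(n)\,\bigl(\log H(P)+n\log2n\bigr).
 \label{eq:measure}
\end{align}
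In particular $\mathsf w_n(\omega)\le C\Psi(n)$, and
$|\omega^n-p/q|>q^{-C\Psi(n)}$ for all integers $p$ and $q\ge(2n)^n$.
\end{mainresult}

The power theorem of \cite{CC} is the case of the lemniscate period and
the binomials $qX^n-p$. Even in that case the explicit threshold for $q$
is new.

\begin{mainresult}[The number of exceptions]\label{main:count}
Suppose that $E$ has complex multiplication, that $E$ and $\eta$ are
defined over $\Q$, and that $\omega$ is real. For $0<\eps\le1$, at most
$C\eps^{-3}\log^2(2/\eps)$ reduced fractions satisfy
\[
 |\omega-p/q|<q^{-2-\eps}.
\]
The denominators $q_r$ of the convergents of $\omega$ satisfy
$\log\log q_r\le C(r\log r)^{2/3}$ for $r\ge2$.
\end{mainresult}

The equality $\mu(\omega)=2$ asserts only that the number of exceptions
is finite, and by itself gives only $\log\log q_r=o(r)$.
Theorem~\ref{thm:field} counts exceptions for any CM period and any
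number field. These results come from the following statement.

\begin{mainresult}[Product inequality]\label{main:product}
Suppose that $E$ has complex multiplication. There is a constant $C$
with the following property. Let $k_0\subset k\subset\C$ be a number
field of degree $n$ over $\Q$. Let $\beta_1,\dots,\beta_m\in k$, and let
real numbers $h_i\ge h(\beta_i)$ and $\kappa_i>2$ satisfy
\[
 |\omega-\beta_i|^{2/n}\le e^{-\kappa_ih_i}\qquad(1\le i\le m).
\]
Put $L=\sum_i\log\kappa_i$. If $h_1\ge Cm^2L$ and
$h_{i+1}\ge8m\kappa_ih_i$ for $1\le i<m$, then
\begin{equation}\label{eq:product}
 \prod_{i=1}^m\frac{\kappa_i^2}{4(\kappa_i-1)}\le Cm^2nL .
\end{equation}
\end{mainresult}

The power $2/n$ is the usual normalization at a complex place. A factor
in \eqref{eq:product} exceeds $1$ as soon as $\kappa_i>2$, and it grows
like $\kappa_i/4$. The first property gives Theorem~\ref{main:count} and
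the second gives Theorem~\ref{main:degree}. Part~\ref{part:one} proves
Theorem~\ref{main:product}, and Part~\ref{part:two} draws the
consequences.

\subsection{The two changes in the method}
The interpolation theorem in \cite{CC} requires each weight to exceed a
multiple of the product of all earlier weights. Such thresholds do not
bound the number of approximants that must be skipped. We need only a
ratio $4(m+1)$ between a source weight and the preceding target weight.
The gain comes from Lemma~\ref{lem:arc}, which bounds the order of a
polynomial along a curve by one lexicographic comparison. It replaces
the local length estimates, persistent components and rigidity arguments
of \cite{CC}.

The second change is in the weights. Each variable receives the source
weight $w_i=h_i$ and its own target weight $v_i=(\kappa_i-1)h_i$. The
analytic estimate then involves the arithmetic mean of $w_i$ and $v_i$,
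while the dimension count involves their geometric mean. The left side
of \eqref{eq:product} is the product of the squared ratios of these
means. The comparison is valid for all $\kappa_i$ at once, so one chart
and one determinant serve both applications.

\subsection{Earlier work and proof dependencies}
We use the separated-weight method introduced by OpenAI for $\pi$
\cite{OAI}, which rests on Laurent's interpolation determinants
\cite{Laurent}. It was adapted to logarithms in \cite{LJZ,Clog}, with
number-field norms in \cite{Clog}, and to CM periods in \cite{Clem,CC}.
The passage from a curve inequality to interpolation, the truncation of
the logarithm and the expansion in the approximation errors come from
these papers. We take the CM grid, the clearing of poles by the sigma
function and the prime-by-prime denominator bound from \cite{CC}.
Theorem~\ref{thm:interp} is a relative of Dyson's lemma, for which
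polynomial separation of the degrees is familiar from \cite{EV}. All
these steps are proved below in the form needed.

Transcendence measures for elliptic periods were studied by Reyssat
\cite{Reyssat}. Bounds linear in the logarithmic height, with a larger
power of the degree, follow from work of Ably \cite{Ably} and of David
and Hirata-Kohno \cite{DH}. They use Chudnovsky's idea of expanding the
elliptic logarithm in an algebraic parameter, as do we; see also
\cite{Bruiltet}. In the CM case \eqref{eq:measure} has the same shape as
Fel'dman's measure for $\pi$ \cite{Feldman,W78}. The model for
Theorem~\ref{main:count} is the work of Davenport and Roth \cite{DR} on
algebraic numbers; compare the later bounds in \cite{AB,BE}.

The outside inputs are standard facts on formal groups, the sigma
function, heights and ample divisors, and the prime estimates of
Chebyshev and Mertens. No transcendence theorem is assumed.

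One expects $\mathsf w_n(\omega)=n$ and $\mu(\omega^n)=2$ for real CM
periods. We prove neither for $n\ge2$, and we do not remove the factor
$\log2n$. Section~\ref{sec:scope} indicates where it enters.

\part{The product inequality}\label{part:one}

\section{The chart at the origin and the grid of periods}
Choose a model $y^2=x^3+A_4x+A_6$ over $k_0$ with $\eta=dx/2y$. After
multiplying $x$ and $y$ by $b_1^2$ and $b_1^3$, for a suitable positive
integer $b_1$, we may assume that $A_4,A_6$ lie in the ring of integers
$\OO$ of $k_0$ and that $\eta=b_1\,dx/2y$. We regard $x,y$ as
$\Lambda$-periodic functions of a variable $z$ with $dz=\eta$.

In the local parameter $t=-x/y$ at the origin $O$, the expansions of
$t^2x$, $t^3y$ and $(dx/2y)/dt$ have coefficients in $\Z[A_4,A_6]$, and
the last has constant term $1$ \cite[IV.1]{Silverman}. Hence
\begin{equation}\label{eq:chart}
 t^2x,\ t^3y\in\OO[[t]],\qquad
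 z=\ell(t)=\sum_{r\ge1}\frac{b_r}{r}\,t^r,\quad b_r\in\OO .
\end{equation}
The conjugates of these series are the corresponding expansions on the
conjugate curves, so they all converge near $0$.

For an integer $D\ge1$, let $V_D$ be the space of functions on $E$ that
are regular away from $O$ and have a pole of order at most $D$ there.
It has dimension $D$ and a basis of monomials $x^i$ and $x^iy$. For such
a basis element $f$, the series $t^Df$ is a product of at most $D$
factors $t$, $t^2x$, $t^3y$.

Let $\sigma$ be the Weierstrass sigma function of $\Lambda$. Then
$\sigma^Df$ is the analogous product of the entire functions $\sigma$,
$\sigma^2x$, $\sigma^3y$. For $\lambda\in\Lambda$ one has
$\sigma(z+\lambda)=\pm e^{\lambda^*(z+\lambda/2)}\sigma(z)$, where the
quasi-period $\lambda^*$ is additive in $\lambda$. Reducing $z$ to a
fundamental domain, and using $\sigma'(0)=1$, gives
\begin{equation}\label{eq:sigma}
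 |\sigma(z)^Df(z)|\le e^{cD(1+|z|^2)},\qquad
 |\sigma'(\lambda)|\ge e^{-c|\lambda|^2}.
\end{equation}

For an integer $N\ge1$ put $\GG_N=\{j_1+j_2\tau:0\le j_1,j_2<N\}$ in the
CM case, and $\GG_N=\{0,\dots,N-1\}$ otherwise. Every $j\in\GG_N$ lies
in $\OO$, has all conjugates at most $cN$ in absolute value, and
satisfies $j\omega\in\Lambda$. Complex multiplication is used only to
obtain $N^2$ such points instead of $N$.

\section{The order of a polynomial along an arc}
In the next lemma the degree is measured in the coordinates
$u_1,\dots,u_r$, whereas the directions normal to the arc are spanned
by $u_0,\dots,u_{r-1}$. This shift of one index produces the saving.

\begin{lemma}\label{lem:arc}
Let $r\ge0$ and $\rho>0$, and let positive weights satisfy
$v_0\le\dots\le v_r$ and $w_{i+1}\ge\rho v_i$ for $0\le i<r$.
Let $F\ne0$ be a polynomial in $u_1,\dots,u_r$ whose coefficients are
holomorphic functions of $u_0$ in a disc, and whose monomials $u^\alpha$
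satisfy $\sum_{i\ge1}w_i\alpha_i\le H$. Let $\Gamma$ be a holomorphic
arc in the domain of $F$ on which none of $u_0,\dots,u_r$ is constant.
Then some derivative $\partial^\nu F$ with
$\sum_{i\ge0}v_i\nu_i\le H/\rho$ is not identically zero on $\Gamma$.
\end{lemma}

\begin{proof}
The case $r=0$ is clear. For $r\ge1$, shrink $\Gamma$ until every $u_i$
is a coordinate on it. It is then defined by
\[
 y_i:=u_i-\phi_i(u_{i+1})=0\qquad(0\le i<r),
\]
with $\phi_i$ holomorphic and $\phi_i'$ nowhere zero. The functions
$y_0,\dots,y_{r-1},u_r$ are local coordinates, so we may expand
\[
 F=\sum_{e\in\N^r}F_e(u_r)\,y_0^{e_0}\cdots y_{r-1}^{e_{r-1}}.
\]
Let $e$ be the lexicographically least index with $F_e\not\equiv0$.
Choose a point of $\Gamma$ where $F_e\neq0$, and translate it to the
origin. This preserves the degree bound and makes $\phi_i(0)=0$.

Restrict to $u_0=0$, and order the monomials in $u_1,\dots,u_r$
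lexicographically by their exponents. The least monomial in $y_i$ is
then $u_{i+1}$. Thus the term of index $e$ has least monomial
$u_1^{e_0}\cdots u_r^{e_{r-1}}$, and every other nonzero term contains
only larger monomials. So this monomial occurs in the polynomial
$F(0,u_1,\dots,u_r)$. It follows that
\[
 \rho\sum_{i<r}v_ie_i\le\sum_{i<r}w_{i+1}e_i\le H .
\]

Now give $u_i$ and $y_i$ the weight $v_i$. Since $v_i\le v_{i+1}$,
neither the triangular change from $(u_0,\dots,u_r)$ to
$(y_0,\dots,y_{r-1},u_r)$ nor its inverse lowers weights. The least
weight of a Taylor monomial of $F$ at the origin is therefore the same
in both systems. In the second system the monomial $y^e$ occurs, and
its weight is at most $H/\rho$. So some $u^\nu$ of weight at most
$H/\rho$ occurs in the first.
\end{proof}

\section{The curve inequality and the packet map}\label{sec:interp}
Fix integers $m,K\ge1$ and positive rational weights $w_0,\dots,w_m$
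and $v_0,\dots,v_m$ such that
\begin{gather}
 v_0\le w_0,\qquad w_i<v_i\quad(1\le i\le m),\tag{W1}\\
 w_{i+1}\ge4(m+1)v_i\quad(0\le i<m),\tag{W2}\\
 K\prod_{i=0}^m\frac{w_i}{v_i}\le\frac12.\tag{W3}
\end{gather}
Then $v_0\le\dots\le v_m$ and $w_1\le\dots\le w_m$. By (W1), condition
(W3) remains true when the factor $i=0$ is omitted. For $\alpha\in\N^m$
we write $w\cdot\alpha=\sum_{i=1}^mw_i\alpha_i$, and similarly for other
weights.

Fix $K$ \emph{centers} $\zeta\in\C^m$ whose $i$th coordinates are
pairwise distinct for each $i$. If $D=H/w_0$ is a positive integer, the
\emph{source} $\mathcal S_H$ is the span of the functions $fX^\alpha$ on
$E\times\mathbb A^m$ with $f\in V_D$ and $w\cdot\alpha\le H$. The
\emph{expansion} of $P\in\mathcal S_H$ at $\zeta$ is the series in
$t,u_1,\dots,u_m$ obtained from $t^DP$ by substituting
\[
 X_i=\zeta_i+u_i+\ell(t).
\]
Give $t$ the weight $v_0$ and $u_i$ the weight $v_i$. The \emph{order}
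of a series is the least weight of one of its monomials. The
\emph{packet} of $P$ at $\zeta$ is the list of coefficients of weight
less than $H$ in its expansion.

\begin{theorem}\label{thm:interp}
Under \textup{(W1)--(W3)}, the map sending $P\in\mathcal S_H$ to its $K$
packets is surjective for all sufficiently large and sufficiently
divisible integers $H$.
\end{theorem}

\subsection{Degree and contact on a curve}
Let $\CC$ be a smooth connected projective curve with a morphism
$\pi:\CC\to E$ and rational functions $X_1,\dots,X_m$. Assume that
$\pi,X_1,\dots,X_m$ are not all constant. With the conventions
$\ord_p0=\infty$, and $\deg\pi=0$ for constant $\pi$, put
\[
 d_p=\max\Bigl(0,\max_i\frac{-\ord_pX_i}{w_i}\Bigr),\qquad
 d(\CC)=\frac{\deg\pi}{w_0}+\sum_pd_p .
\]
If $p$ maps to $(O,\zeta)$ for a center $\zeta$, put
\[
 \mu_p=\min\Bigl(\frac{\ord_pt}{v_0},\
 \min_i\frac{\ord_p(X_i-\zeta_i-\ell(t))}{v_i}\Bigr).
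\]
Put $\mu_p=0$ at all other points, and $\mu(\CC)=\sum_p\mu_p$. A series
of order at least $H'$ at $\zeta$ vanishes to order at least $H'\mu_p$
at such a point $p$.

\begin{proposition}\label{prop:curve}
There is a rational $\delta'>0$, depending only on the weights, such
that $(1+\delta')\mu(\CC)\le d(\CC)$ for all such curves.
\end{proposition}

\begin{proof}
Put $\delta=1/(4(m+1))$, so that $(1+2\delta)^{m+1}<2$. There is nothing
to prove if $\pi$ is a constant other than $O$. Three cases remain.

\emph{Case 1: $\pi$ is nonconstant.} As $H\to\infty$, the dimension of
$\mathcal S_H$ is asymptotic to $H^{m+1}/(m!\,w_0\cdots w_m)$. The number
of coefficients of weight less than $(1+2\delta)H$ at all the centers is
asymptotic to
\[
 \frac{K(1+2\delta)^{m+1}H^{m+1}}{(m+1)!\,v_0\cdots v_m}.
\]
By (W3), for some large $H$ there is a nonzero $P\in\mathcal S_H$ whose
expansions all have order at least $(1+2\delta)H$.

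The commuting derivations
\[
 \partial_0=\frac{\partial}{\partial z}+\sum_i\frac{\partial}{\partial X_i},
 \qquad\partial_i=\frac{\partial}{\partial X_i}\quad(1\le i\le m)
\]
are the coordinate derivations for the local coordinates $z$ and
$X_i-z$. None of these coordinates is constant on an arc of $\CC$.
Indeed, $dX_i=\pi^*\eta$ would make a nonzero holomorphic differential
exact. Lemma~\ref{lem:arc}, with $\rho=1/\delta$, gives a multi-index
$\nu$ of weight $\sum_iv_i\nu_i\le\delta H$ such that
$g=(\partial^\nu P)|_\CC$ is nonzero. Choose $\nu$ of least weight with
this property. All lower derivatives of $P$ vanish on $\CC$, so
Leibniz's rule gives
\[
 \bigl(\partial^\nu(t^DP)\bigr)\big|_\CC=t^Dg .
\]

The coefficients of $P$, as a polynomial in $X$, are regular away from
$O$, and those of $t^DP$ are regular at $O$. The derivations preserve
regularity and do not raise the weighted degree in $X$. At a center,
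$z$ and $t$ differ by a unit factor, so $\partial_i$ lowers the order by
at most $v_i$. Therefore, at every point $p$,
\[
 \ord_pg+D\ord_p(\pi^*O)\ge(1+\delta)H\mu_p-Hd_p ,
\]
where at most one of $\mu_p,d_p$ is nonzero. Summing over $p$ and using
$\sum_p\ord_pg=0$ yields $(1+\delta)\mu(\CC)\le d(\CC)$.

\emph{Case 2: $\pi=O$ and no $X_i$ is constant.} Now $t=0$ on $\CC$.
Condition (W3), without its factor $i=0$, gives a nonzero $P\in\C[X]$ of
weighted degree at most $H$ that has order at least $(1+2\delta)H$ in
the variables $X_i-\zeta_i$ at each center. Apply Lemma~\ref{lem:arc} to
the coordinates $X_1,\dots,X_m$. It gives a derivative of $P$ of weight
at most $\delta H$ whose restriction $g$ to $\CC$ is nonzero. Then
$\ord_pg\ge(1+\delta)H\mu_p-Hd_p$ for all $p$, and we conclude as before.

\emph{Case 3: $\pi=O$ and some $X_i$ is constant.} The curve meets at
most one center, since the $i$th coordinates of the centers are
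distinct. Suppose that it meets $\zeta$, and choose $l$ with $X_l$
nonconstant. Comparing the zeros and poles of $X_l-\zeta_l$ gives
$v_l\,\mu(\CC)\le w_l\,d(\CC)$.

We may therefore take $1+\delta'=\min(1+\delta,v_1/w_1,\dots,v_m/w_m)$.
\end{proof}

\subsection{From the curve inequality to surjectivity}
\begin{proof}[Proof of Theorem~\ref{thm:interp}]
After scaling, the weights are integers. Let $H_0$ be a common multiple
of them. Let $W=\mathbb P(1,w_1,\dots,w_m)$ be the weighted projective
compactification of $\mathbb A^m$, and put
\[
 \mathcal L=\OO_E\bigl((H_0/w_0)\,O\bigr)\boxtimes\OO_W(H_0).
\]
This line bundle on $E\times W$ is ample, and
$H^0(\mathcal L^e)=\mathcal S_{eH_0}$ for $e\ge1$. Let $\mathcal I$ be
the ideal sheaf, trivial away from the points $(O,\zeta)$, whose
completion at each of them is generated by $t^{H_0/v_0}$ and the
$u_i^{H_0/v_i}$. Blow up $\mathcal I$. Write $\mathcal A$ for the
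pullback of $\mathcal L$ and $\mathcal E$ for the exceptional divisor.

Consider an irreducible curve on the blowup, with normalization $\CC$.
If it is contracted, then $\mathcal A\cdot\CC=0$ and
$\mathcal E\cdot\CC<0$. If it lies over the boundary of
$E\times\mathbb A^m$, then $\mathcal E\cdot\CC=0$. Otherwise
\[
 \mathcal A\cdot\CC=H_0\,d(\CC),\qquad
 \mathcal E\cdot\CC=H_0\,\mu(\CC).
\]
The first equality holds because $1$ and the $X_i^{H_0/w_i}$ generate
$\OO_W(H_0)$. The second records the least order of a generator of
$\mathcal I$ at each point.

By Proposition~\ref{prop:curve}, $\mathcal A-(1+\delta')\mathcal E$ is
nef. Also $\mathcal A-\eps\mathcal E$ is ample for small rational
$\eps>0$. The class $\mathcal A-\mathcal E$ is a combination of these
two with positive coefficients. It is ample because the sum of a nef
and an ample class is ample \cite[Corollary 1.4.10]{Laz}. For large $e$,
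the cohomology of $e(\mathcal A-\mathcal E)$ on the blowup equals that
of $\mathcal L^e\otimes\mathcal I^e$ \cite[Lemma 5.4.24]{Laz}. Serre
vanishing now gives $H^1(\mathcal L^e\otimes\mathcal I^e)=0$ for large
$e$. So $\mathcal S_{eH_0}$ surjects onto the sections of
$\mathcal L^e$ modulo $\mathcal I^e$. All elements of $\mathcal I^e$
have order at least $eH_0$, so this quotient surjects onto the packets.
\end{proof}

\section{Arithmetic lower bound for the selected minor}\label{sec:arith}
In this section and the next, $k_0\subset k\subset\C$ is a number field
of degree $n$. We fix $N\ge1$, put $K=|\GG_N|$, and take weights
satisfying (W1)--(W3). Set
\[
 a_i=\frac{w_i+v_i}2,\qquad
 L=\sum_{i=1}^m\log\Bigl(1+\frac{v_i}{w_i}\Bigr),\qquad
 Q=\prod_{i=1}^m\frac{v_i}{a_i}.
\]
Let $\beta_1,\dots,\beta_m\in k^\times$ satisfy
\begin{equation}\label{eq:hyp}
 h(\beta_i)\le w_i,\qquad|\omega-\beta_i|\le e^{-na_i}.
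\end{equation}
The centers are $(j\beta_1,\dots,j\beta_m)$ for $j\in\GG_N$.

The matrix of the packet map has rows $(j,s,\gamma)$ with
$v_0s+v\cdot\gamma<H$. Its columns are the pairs $(f,\alpha)$, where $f$
is a basis monomial of $V_D$ and $w\cdot\alpha\le H$. Its entries are
\begin{equation}\label{eq:entry}
 \binom\alpha\gamma\,[t^s]\ t^Df\prod_{i=1}^m
 \bigl(j\beta_i+\ell(t)\bigr)^{\alpha_i-\gamma_i}\in k,
\end{equation}
and are zero unless $\gamma\le\alpha$. The number of rows is
\begin{equation}\label{eq:rows}
 M\sim\frac{KH^{m+1}}{(m+1)!\,v_0\cdots v_m}.
\end{equation}
For arbitrarily large $H$, Theorem~\ref{thm:interp} provides a nonzero
$M\times M$ minor $\Delta$ using all the rows. Both estimates below
concern this minor. Put
\[
 \bar w=\frac1{MH}\sum_{\rm rows}w\cdot\gamma,\qquad
 \bar v=\frac1{MH}\sum_{\rm rows}v\cdot\gamma\le1 .
\]
A term $o(1)$ tends to zero as $H\to\infty$ with all other data fixed,
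uniformly in the choice of columns.

The denominator bound is a uniform version of the one in
\cite[Part~2]{CC}.

\begin{lemma}\label{lem:denom}
Let $S>0$ and $2\le B\le U$. There is a positive integer $\DD$ with
$\log\DD\le cS(1+\log(U/B))$ that is divisible by every product
$r_1\cdots r_e$ of positive integers with
\[
 e\le S/B,\qquad r_l\le U,\qquad r_1+\dots+r_e\le S .
\]
\end{lemma}

\begin{proof}
Let $\DD$ be the least common multiple of these products. The exponent
of a prime $p$ in $r$ is at most both $\log r/\log p$ and $r/p$. Its
exponent in $\DD$ is thus at most both $(S/B)\log U/\log p$ and $S/p$.
Use the first bound for $p\le B$ and the second for $B<p\le U$. The
estimates of Chebyshev and Mertens give
\[
 \log\DD\le\frac SB\sum_{p\le B}\log U+S\sum_{B<p\le U}\frac{\log p}p
 \le cS\,\frac{\log U}{\log B}+S\bigl(\log(U/B)+c\bigr).
\]
Finally, $\log U/\log B\le1+\log(U/B)/\log2$.
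\end{proof}

\begin{proposition}\label{prop:lower}
The selected minor satisfies
\[
 \frac{2\log|\Delta|}{nMH}\ge\bar w-1
 -c\Bigl(\frac L{v_0}+\frac{\log2N}{w_1}\Bigr)-o(1).
\]
\end{proposition}

\begin{proof}
Let $\ell_i$ be the sum of the terms of $\ell$ of degree at most
$v_i/v_0$. The series $\ell-\ell_i$ has order greater than $v_i$. Hence
the substitution $u_i\mapsto u_i+\ell-\ell_i$ acts on packets. The
action is unipotent, since it only adds terms of lower degree in $u$.
So $\Delta$ is unchanged if $\ell$ is replaced by $\ell_i$ in the $i$th
factor of \eqref{eq:entry}. We make this replacement.

Apply Lemma~\ref{lem:denom} for each $i$, with $S=H/v_0$, $B=w_i/v_0$
and $U=v_i/v_0$. Note that $B\ge2$ by (W2), that $\alpha_i\le S/B$, and
that $s\le S$. Let $\DD$ be the product of the $m$ resulting integers.
Then $\log\DD\le cLH/v_0$. By \eqref{eq:chart}, at each finite place of
$k$ the absolute value of $\DD$ times an entry is at most
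\begin{equation}\label{eq:local}
 \prod_i\max(1,|\beta_i|)^{\alpha_i-\gamma_i}.
\end{equation}
At an archimedean place, use Cauchy's inequality on a fixed small
circle on which all conjugates of the series \eqref{eq:chart} converge
absolutely. Since $s,D\le H/v_0$ and $|\alpha|\le H/w_1$, an entry is at
most \eqref{eq:local} multiplied by $c^{H/v_0}(cN)^{H/w_1}$.

Put $J_i=\sum_{\rm columns}\alpha_i-\sum_{\rm rows}\gamma_i$, summing
over the selected columns. In every nonzero term of the determinant the
exponents $\alpha_i-\gamma_i$ are nonnegative and add up to $J_i$. In
particular $J_i\ge0$. Apply the product formula to $\DD^M\Delta$. The
given embedding of $k$ defines a complex place, which has weight $2/n$.
Using the preceding bounds at all other places, we get
\[
 \frac2n\log|\Delta|\ge-\sum_iJ_ih(\beta_i)-\log M!
 -cMH\Bigl(\frac L{v_0}+\frac{\log2N}{w_1}\Bigr).
\]
To finish, note that
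$\sum_iJ_ih(\beta_i)\le\sum_iJ_iw_i\le MH(1-\bar w)$ and that
$\log M!=o(MH)$.
\end{proof}

\section{Analytic upper bound for the same minor}

\begin{proposition}\label{prop:upper}
If $K\ge6nv_0Q$, then
\[
 \frac{2\log|\Delta|}{nMH}\le\bar w-1-\frac1{m+2}
 +\frac cn\Bigl(\frac1{v_0}+\frac{N^2}{w_0}+\frac{\log2N}{w_1}\Bigr)+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Passage to entire functions.} At the center $j$, substitute
$t=t(z)$ and then multiply by the unit $(\sigma(j\omega+z)/t(z))^D$. On
the rows with given $j$ and $\gamma$ this operation is triangular, with
diagonal entries $b_1^{D-s}\sigma'(j\omega)^D$. Put $g_f=\sigma^Df$ and
$\eps_{ji}=j(\beta_i-\omega)$. Since $f$ has period $j\omega$, the new
matrix $\mathsf B$ has entries
\[
 \binom\alpha\gamma[z^s]\ g_f(j\omega+z)
 \prod_i(j\omega+z+\eps_{ji})^{\alpha_i-\gamma_i}.
\]
By \eqref{eq:sigma},
\begin{equation}\label{eq:transport}
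 \log|\Delta|\le\log|\det\mathsf B|
 +cMH\Bigl(\frac1{v_0}+\frac{N^2}{w_0}\Bigr).
\end{equation}

\emph{Factorization.} Put $R=e\,(1+\max_j|j\omega|)$, so that
$R\le cN$. We use the identity
\[
 \binom\alpha\gamma\prod_i(Z+\eps_{ji})^{\alpha_i-\gamma_i}
 =\sum_{\gamma\le\xi\le\alpha}\binom\xi\gamma\eps_j^{\xi-\gamma}
 \binom\alpha\xi Z^{|\alpha|-|\xi|}
\]
and expand the entire functions $g_f(Z)Z^{|\alpha|-|\xi|}$ in powers of
$Z/R$. This gives $\mathsf B=\mathsf B'\mathsf B''$. The inner index is
$(l,\xi)\in\N\times\N^m$ with $w\cdot\xi\le H$, and
\begin{align*}
 \mathsf B'_{(j,s,\gamma),(l,\xi)}
 &=\binom\xi\gamma\eps_j^{\xi-\gamma}\,[z^s]\Bigl(\frac{j\omega+z}R\Bigr)^l,\\
 \mathsf B''_{(l,\xi),(f,\alpha)}
 &=\binom\alpha\xi R^l\,[Z^l]\ g_f(Z)Z^{|\alpha|-|\xi|}.
\end{align*}
An entry is zero if its binomial coefficient is zero. Put
$\varphi(l,\xi)=l+n\,a\cdot\xi$. Apply Cauchy's inequality on $|z|=1$
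and on $|Z|=R$. Together with \eqref{eq:hyp} and \eqref{eq:sigma}, it
bounds the entries by
\[
 |\mathsf B'|\le(cN)^{H/w_1}e^{n\,a\cdot\gamma-\varphi(l,\xi)},\qquad
 |\mathsf B''|\le(cN)^{H/w_1}e^{cN^2H/w_0}.
\]
In particular the sums over $l$ converge absolutely. Since
$\sum_{\rm rows}a\cdot\gamma=MH(\bar w+\bar v)/2$, the Cauchy--Binet
formula yields
\begin{equation}\label{eq:binet}
 \log|\det\mathsf B|\le\frac{nMH}2(\bar w+\bar v)+\log\Sigma+2\log M!
 +cMH\Bigl(\frac{N^2}{w_0}+\frac{\log2N}{w_1}\Bigr).
\end{equation}
Here $\Sigma$ is the sum of $\exp(-\sum_{(l,\xi)\in\Xi}\varphi(l,\xi))$
over all sets $\Xi$ of $M$ distinct inner indices.

\emph{The sum over distinct indices.} Put $\theta=1/(m+2)$ and
$\Phi=n(1+\theta)H$. Then
\[
 e^{M\Phi}\,\Sigma\le\prod_{(l,\xi)}\bigl(1+e^{\Phi-\varphi(l,\xi)}\bigr).
\]
We have $\log(1+e^x)\le\max(x,0)+e^{-|x|}$ for real $x$. The terms
$e^{-|x|}$ contribute $O(1)$ for each $\xi$, and so $O(H^m)$ in all.
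Comparison with an integral over a simplex gives
\[
 \sum_{(l,\xi)\in\N^{m+1}}\max\bigl(\Phi-\varphi(l,\xi),0\bigr)
 \sim\frac{\Phi^{m+2}}{(m+2)!\,n^ma_1\cdots a_m}.
\]
By \eqref{eq:rows}, this quantity divided by $nMH$ tends to
\[
 \frac{(1+\theta)^{m+2}}{m+2}\cdot\frac{nv_0Q}K\le\frac{e\theta}6<\frac\theta2 .
\]
Hence $\log\Sigma\le-nMH(1+\theta/2-o(1))$. Insert this in
\eqref{eq:binet}, and use \eqref{eq:transport} and $\bar v\le1$.
\end{proof}

\section{The parameter choice and conclusion}\label{sec:param}
Let $H\to\infty$ in Propositions~\ref{prop:lower} and~\ref{prop:upper}.
The terms $\bar w-1$ cancel, and we obtain the following.

\begin{proposition}\label{prop:compare}
There is an integer $c_0\ge1$, depending only on the fixed data, such
that the hypotheses of Section~\ref{sec:arith} and $K\ge6nv_0Q$ imply
\[
 \frac1{m+2}\le c_0\Bigl(\frac L{v_0}+\frac{N^2}{nw_0}
 +\frac{\log2N}{w_1}\Bigr).
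\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main:product}]
The hypotheses survive a small increase of $h_i$ accompanied by a small
decrease of $\kappa_ih_i$. The conclusion passes to limits. So we may
assume that $h_i$ and $\kappa_i$ are rational. Put
\[
 w_i=h_i,\qquad v_i=(\kappa_i-1)h_i\qquad(1\le i\le m).
\]
Then \eqref{eq:hyp} holds and the two definitions of $L$ agree. If $C$
is large, then $|\omega-\beta_i|\le e^{-h_1}<|\omega|$, so $\beta_i\ne0$.
Let $\Pi$ denote the left side of \eqref{eq:product}. We have $Q\ge1$
and
\begin{equation}\label{eq:means}
 Q^2\prod_{i=1}^m\frac{w_i}{v_i}=\prod_{i=1}^m\frac{w_iv_i}{a_i^2}=\frac1\Pi .
\end{equation}

Put $G=4c_0(m+2)$ and $v_0=\lceil GL\rceil\le2GL$. Let $N$ be the least
integer for which $K=|\GG_N|\ge6nv_0Q$, and put $w_0=GN^2/n$. Then
$w_0\ge K/n\ge v_0$, so (W1) holds. For large $C$, the assumption
$h_1\ge Cm^2L$ gives $w_1\ge4(m+1)v_0$. The other inequalities in (W2)
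follow from $h_{i+1}\ge8m\kappa_ih_i$.

We claim that (W3) fails. If it held, we would have
$2N\le2K\le\prod_{i\ge1}v_i/w_i\le e^L$, and hence
$w_1\ge v_0\ge G\log2N$. Each of the three terms in
Proposition~\ref{prop:compare} would then be at most $1/G$. That
proposition would give $1\le3/4$. This proves the claim, which says that
\begin{equation}\label{eq:fail}
 \frac{GKN^2}{nv_0}\prod_{i=1}^m\frac{w_i}{v_i}>\frac12 .
\end{equation}

In the CM case $N^2=K\le24nv_0Q$. By \eqref{eq:means} and
\eqref{eq:fail},
\[
 \Pi<2\cdot24^2\,Gnv_0\le4\cdot24^2\,G^2nL\le Cm^2nL .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:noncm}
If $E$ does not have complex multiplication, the remaining hypotheses of
Theorem~\ref{main:product}, with $m=1$, imply
$\kappa_1\le Cn^2\log^2\kappa_1$.
\end{proposition}

\begin{proof}
The derivation of \eqref{eq:fail} did not use complex multiplication.
Now $Q<2$ and $K=N\le13nv_0$. So \eqref{eq:fail} gives
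$\kappa_1-1\le cn^2v_0^2$, and $v_0\le c\log\kappa_1$.
\end{proof}

\part{Bounded degree and the number of exceptions}\label{part:two}

\section{Approximants of bounded degree, and powers}
\begin{proof}[Proof of Theorem~\ref{main:degree}]
Let $C_0$ be a constant valid in Theorem~\ref{main:product} or
Proposition~\ref{prop:noncm}, according to the case. The field
$k=k_0(\beta)$ has degree $n'\le[k_0:\Q]\,n$. Put
\[
 \kappa=C_1\Psi(n),\qquad h_1=h(\beta)+C_0\log\kappa ,
\]
where $C_1$ is a large constant. Then
$\log\kappa\le c(1+\log C_1)\log2n$. We can thus choose $C_1$,
independently of $n$, so that $\kappa>2$ and
\[
 \kappa/4>C_0n'\log\kappa\quad\text{(CM case)},\qquad
 \kappa>C_0n'^2\log^2\kappa\quad\text{(otherwise)}.
\]
The relevant conclusion for $m=1$ now fails, although
$h_1\ge C_0\log\kappa$. Therefore
$|\omega-\beta|^{2/n'}>e^{-\kappa h_1}$, which gives \eqref{eq:approx}.
In particular $\omega$ is transcendental.

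The passage to polynomials is the classical one. Let $\mathsf M(P)$ be
the Mahler measure. First suppose that $P$ is primitive and irreducible
of degree $d\ge1$, and let $\beta$ be a root nearest to $\omega$. Then
$d\,h(\beta)=\log\mathsf M(P)$. Every other root $\beta'$ satisfies
$|\beta-\beta'|\le2|\omega-\beta'|$, so
\[
 |P(\omega)|\ge2^{1-d}\,|\omega-\beta|\,|P'(\beta)| .
\]
The absolute values of the coefficients of $P'$ sum to at most
$d\,2^d\mathsf M(P)$. Liouville's inequality therefore gives
$\log|P'(\beta)|\ge-2d\log\mathsf M(P)-2d^2$. With \eqref{eq:approx} we
obtain
\[
 \log|P(\omega)|\ge-C\Psi(d)\bigl(\log\mathsf M(P)+d\log2d\bigr).
\]
For general $P$, add these inequalities over its irreducible factors,
counted with multiplicity. Since $\Psi$ is increasing, and $\mathsf M$
is multiplicative with $\mathsf M(P)\le(n+1)H(P)$, this proves
\eqref{eq:measure}.

For the last assertion we may assume that $|\omega^n-p/q|\le1$. Then
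$P=qX^n-p$ has $\log H(P)\le\log q+cn$. If $q\ge(2n)^n$, it follows that
$\log H(P)+n\log2n\le c\log q$, and \eqref{eq:measure} applies.
\end{proof}

\section{Counting the exceptional approximants}

\begin{theorem}\label{thm:field}
Suppose that $E$ has complex multiplication. Let $k_0\subset k\subset\C$
be a number field of degree $n$, and let $0<\eps\le1$. The number of
$\beta\in k$ with
\[
 |\omega-\beta|^{2/n}\le e^{-(2+\eps)h(\beta)},\qquad h(\beta)\ge4/\eps,
\]
is at most
\[
 C\eps^{-3}\log(2n/\eps)\,\log\bigl(2\eps^{-1}\log2n\bigr).
\]
\end{theorem}

\begin{proof}
We begin with the usual gap principle. Let $\beta\ne\beta'$ be solutions
with heights $h\le h'$. Liouville's inequality and the triangle
inequality give
\[
 \tfrac12e^{-h-h'}\le|\beta-\beta'|^{2/n}\le2e^{-(2+\eps)h}.
\]
Hence $h'\ge(1+\eps)h-\log4\ge(1+\eps/2)h$.

Let $C_0$ be the constant of Theorem~\ref{main:product}. For
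$\kappa=2+\eps$ we have $\log\kappa<2$ and
\[
 \frac{\kappa^2}{4(\kappa-1)}\ge1+\frac{\eps^2}8\ge e^{\eps^2/9}.
\]
Take $m=\lceil C_1\eps^{-2}\log(2n/\eps)\rceil$, with a constant $C_1$
large enough that $e^{m\eps^2/9}>2C_0m^3n$. Then take
$g=\lceil C_2\eps^{-1}\log2m\rceil$, with a constant $C_2$ large enough
that
\[
 (1+\eps/2)^g\ge\max(2C_0m^3,\,24m).
\]

Suppose that there are more than $mg$ solutions. List them by increasing
height, and let $\beta_i$ be the one in position $ig+1$, for
$1\le i\le m$. Put $h_i=h(\beta_i)$ and $\kappa_i=2+\eps$, so that
$L<2m$. The gap principle gives $h_1\ge2C_0m^3$ and $h_{i+1}\ge24mh_i$.
Theorem~\ref{main:product} applies and yields
$e^{m\eps^2/9}\le2C_0m^3n$, a contradiction. So there are at most $mg$
solutions, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:count}]
Take $k=k_0=\Q(\tau)$, so that $n=2$. A reduced solution $p/q$ has
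$\log q\le h(p/q)\le\log q+c$. If $\log q\ge c/\eps$ for a suitable $c$,
it is counted by Theorem~\ref{thm:field} with $\eps/2$ in place of
$\eps$. The solutions with $T\le q<2T$ lie in an interval of length
$2T^{-2}$ and are at least $(2T)^{-2}$ apart, so there are at most nine.
Thus only $O(1/\eps)$ solutions have $\log q<c/\eps$. This proves the
first assertion.

For $i\ge2$ write $q_{i+1}=q_i^{1+\delta_i}$. The $i$th convergent lies
at distance less than $q_i^{-2-\delta_i}$ from $\omega$. By
Theorem~\ref{main:degree} with $n=1$, all $\delta_i$ are at most $C$. By
the first assertion, at most $C\eps^{-3}\log^2(2/\eps)$ of them are at
least $\eps$, for $0<\eps\le1$. Integrating this bound gives, for
$0<\eps_0\le1$,
\[
 \log\log q_r-\log\log q_2\le\sum_{2\le i<r}\delta_i
 \le r\eps_0+C\eps_0^{-2}\log^2(2/\eps_0).
\]
Choose $\eps_0=r^{-1/3}(\log r)^{2/3}$.
\end{proof}

\section{Order of choices and remaining scope}\label{sec:scope}
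The constant $c_0$ depends only on the fixed data. The field $k$ and the
approximants are given next. They determine $v_0$, $N$ and $w_0$, and
only then does $H$ tend to infinity. The threshold for $H$ in
Theorem~\ref{thm:interp} does not enter Proposition~\ref{prop:compare}.
This is why all constants are effective. The discriminant of $k$ never
appears, because the product formula is applied to a single determinant.
Theorem~\ref{main:count} bounds the number of exceptional fractions but
not their size.

The factor $L$ in \eqref{eq:product} comes from the denominators of the
elliptic logarithm at the primes between $w_i/v_0$ and $v_i/v_0$. For
$m=1$ it produces the factor $\log2n$ in $\Psi(n)$. Using many
approximants does not remove this loss in the present argument, since
they must lie in one field, and the compositum of $m$ fields of degree
$n$ can have degree $n^m$. We therefore leave open whether
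$\mathsf w_n(\omega)=O(n)$, that is, whether CM periods are $S$-numbers
in Mahler's classification.

\end{document}
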